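# Existence of rotating boson stars in general relativity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rotating boson stars exist. For every winding number $\ell$ and every frequency slightly below the boson mass, the Einstein–Klein–Gordon equations have a geodesically complete, asymptotically flat solution on $\mathbb R^4$ with a stationary axisymmetric metric. Its angular momentum is $J=\ell N$, where $N>0$ is the particle number. The solutions form an analytic branch and are gravitationally bound. The result allows any analytic self-interaction and any subcritical electric charge. It follows from a theorem for general symmetry classes, which also gives dipolar stars, $\ell$-boson stars, and static stars with no continuous spatial symmetry. The proof extends to gravity the reduced-functional method of Benci and Fortunato for hylomorphic vortices. It needs neither uniqueness nor nondegeneracy of the Newtonian limit.

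## 1. Introduction

### 1.1 The problem

Let $g$ be a Lorentzian metric on $\mathbb R^{1+3}$, $A$ a real one-form, and $\psi$ a field with values in $\mathbb C^d$. Put
$$F=dA,\qquad D_\mu=\nabla_\mu-iqA_\mu,\qquad \langle z,z'\rangle=\operatorname{Re}(\bar z\cdot z'),\qquad \mathfrak j^\nu=\langle i\psi,D^\nu\psi\rangle .$$
The Einstein–Maxwell–Klein–Gordon system is
$$G_{\mu\nu}=T_{\mu\nu},\qquad \nabla_\mu F^{\mu\nu}=-q\,\mathfrak j^\nu,\qquad D^\mu D_\mu\psi=V'(|\psi|^2)\psi, \tag{1}$$
where
$$T_{\mu\nu}=2F_{\mu\alpha}F_\nu{}^\alpha+2\langle D_\mu\psi,D_\nu\psi\rangle-g_{\mu\nu}\Big(\tfrac12F_{\alpha\beta}F^{\alpha\beta}+\langle D^\alpha\psi,D_\alpha\psi\rangle+V(|\psi|^2)\Big).$$
We use geometric units and absorb the factor $8\pi$ into $T$. Throughout, $V$ is real-analytic near $0$, with $V(0)=0$ and $V'(0)=1$, so the boson mass is $1$. The case $d=1$, $q=0$, $A=0$, $V(s)=s$ is the Einstein–Klein–Gordon system.

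We write $\eta=\operatorname{diag}(-1,1,1,1)$. The symbols $\nabla$ and $\Delta$ without indices are Euclidean operators on $\mathbb R^3$. The notation $O_2(|x|^{-\tau})$ means that derivatives of order $j\le2$ are $O(|x|^{-\tau-j})$.

**Definition.** A *boson star* of frequency $\omega$ is a real-analytic solution of (1) on $\mathbb R^{1+3}$, with $g$ and $A$ independent of $t$ and $\psi=e^{-i\omega t}\phi(x)\not\equiv0$, such that:

1. $\partial_t$ is everywhere timelike, the slices $t=\text{const}$ are spacelike Cauchy surfaces, and $g$ is geodesically complete.
2. $\phi$ and its first two derivatives decay exponentially, and
$$g_{\mu\nu}=\eta_{\mu\nu}+\frac{2M}{|x|}\delta_{\mu\nu}+O_2(|x|^{-3/2}),\qquad A=-\frac{qN}{|x|}\,dt+O_2(|x|^{-3/2}). \tag{2}$$

Here $M$ is the ADM mass and $N=\frac1{4\pi}\int\sqrt{-g}\,\mathfrak j^0dx$ is the particle number.

### 1.2 Previous results

**Spherical stars.** These were found numerically by Kaup and by Ruffini and Bonazzola in 1968–69. Bizoń and Wasserman [BW] proved their existence by a shooting argument for ordinary differential equations.

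**Non-spherical stars.** Rotating stars were computed by Schunck and Mielke [SM] and by Yoshida and Eriguchi [YE]. Later computations found odd-parity [KKLS], charged rotating [CKK], dipolar and multipolar [HKPRS] stars. See [G+] for the current numerical state of the art. To my knowledge, none of these has been proved to exist.

**Black holes with scalar hair.** The closest theorem is due to Chodosh and Shlapentokh-Rothman [CS]. They construct Einstein–Klein–Gordon black holes near Kerr, for sufficiently large winding number. After their Open Problem 1, they remark that continuing this family until the black hole disappears "would provide the first rigorous construction of a non-spherically symmetric boson star."

**Other matter models.** Slowly rotating bodies have been constructed for fluids [He], elastic matter [ABS] and Vlasov matter [AKR]. Boson stars have no slow-rotation limit [KKF], because $J/N$ is an integer. Spherical Einstein–Dirac solitons have been obtained from the nondegenerate radial ground state of the Choquard equation [RN, St]. I know of no such nondegeneracy result for vortices.

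**Newtonian theory.** Solutions of Choquard equations are known in many symmetry classes [CCS, GV, X]. The existence of nonrelativistic $\ell$-boson stars as energy minimizers is proved in [CNS].

### 1.3 Results

Let $(r,\theta,x_3)$ be cylindrical coordinates.

**Theorem 1 (rotating boson stars).** *Let $d=1$, $|q|<1$, $\ell\in\mathbb Z$ and $p=\pm1$. There is $\omega_0<1$ such that for every $\omega\in(\omega_0,1)$ there is a boson star with*
$$\psi=e^{i(\ell\theta-\omega t)}f(r,x_3),\qquad f\text{ real},\qquad f(r,-x_3)=p\,f(r,x_3),$$
*and with the following properties.*

* *The fields $g$ and $A$ are axisymmetric, and $g$ is invariant under $(t,\theta)\mapsto(-t,-\theta)$.*
* *If $p=1$, then $f>0$ on $\{r>0\}$. If $p=-1$, then $f>0$ on $\{r>0,\ x_3>0\}$.*
* *The Komar angular momentum is $J=\ell N$, and $0<M<N$.*

*These stars form a branch with all the properties in Theorem 2.*

To state the general theorem, consider pairs $\gamma=(O,S)$, where $O\in O(3)$ and $S$ is a unitary or antiunitary map of $\mathbb C^d$. Set $s_\gamma=1$ in the unitary case and $s_\gamma=-1$ in the antiunitary case. Put $\hat\gamma(t,x)=(s_\gamma t,Ox)$. Then $\gamma$ acts on solutions by
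$$(g,A,\psi)\mapsto(\hat\gamma_*g,\ s_\gamma\hat\gamma_*A,\ S\psi\circ\hat\gamma^{-1}).$$
This preserves the form $\psi=e^{-i\omega t}\phi$, with $(\gamma\phi)(x)=S\phi(O^{-1}x)$. We write $\gamma x=Ox$.

A compact group $\mathcal G$ of such pairs is *admissible* if it fixes no nonzero point of $\mathbb R^3$ and the real Hilbert space
$$\mathcal H=\{u\in H^1(\mathbb R^3,\mathbb C^d):\gamma u=u\text{ for all }\gamma\in\mathcal G\}$$
is nonzero.

Put $\kappa=1-q^2$ and $U_u=(-\Delta)^{-1}|u|^2$. The Newtonian limit will be the Choquard equation
$$-\Delta u+u=2\kappa\,U_u\,u. \tag{3}$$

**Theorem 2 (general symmetry classes).** *Let $|q|<1$ and let $\mathcal G$ be admissible. There are $\omega_0<1$ and $\mathcal G$-invariant boson stars, one for each $\omega\in(\omega_0,1)$, with the following properties.*

*(a) There is an analytic function $\varepsilon(\omega)$, asymptotic to $\sqrt{1-\omega^2}$ as $\omega\to1$, such that the fields $(k,a,u)$ defined by*
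$$g=\eta+\varepsilon^2k(\varepsilon x),\qquad A=\varepsilon^2a(\varepsilon x),\qquad \phi=\varepsilon^2u(\varepsilon x) \tag{4}$$
*depend analytically on $\omega$ in the spaces of Section 2. As $\omega\to1$ they converge to $(2U_{u_0}\delta_{\mu\nu},\,-qU_{u_0}dt,\,u_0)$, where $u_0\in\mathcal H$ is a nonzero solution of (3).*

*(b) $N$ decreases strictly to $0$ as $\omega\uparrow1$. Thus every sufficiently small particle number occurs.*

*(c) $M/N=1-\frac13(1-\omega)+o(1-\omega)$.*

*(d) If $q=0$, then $A=0$.*

Equation (3) has no nonzero $H^1$ solution when $|q|\ge1$. So the range of $q$ is optimal for branches of this kind.

**Corollary 3 (static stars).** *For $|q|<1$ and all $\omega<1$ close to $1$, there are static boson stars of each of the following types.*

1. *Dipolar stars: $d=1$, and $\phi$ is real, axisymmetric and odd in $x_3$.*
2. *Polyhedral stars: $d=1$, the metric has the symmetries of a prescribed Platonic solid, and no nonzero Killing field of the slice $t=0$ preserves $|\phi|^2$.*
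3. *$\ell$-boson stars, computed in [A+]: $d=2\ell+1$ with $\ell\geq0$, the metric is spherically symmetric, and $\phi=f(|x|)\,(Y_{\ell m}(x/|x|))_{|m|\le\ell}$.*

These are exact solutions of (1) in the weak-field regime. We make no claim about stability, about the strong-field part of the numerical branches, or about the black-hole continuation proposed in [CS].

### 1.4 The method

Benci and Fortunato [BF] construct vortices of the Klein–Gordon–Maxwell system in flat space, where the action is strongly indefinite. They eliminate the electric potential and the frequency, and obtain a reduced functional that is bounded below. They study its minimizing sequences in a symmetry class that is a natural constraint. These sequences cannot vanish, because the energy per unit charge is less than the boson mass. They call such vortices *hylomorphic*.

We apply this scheme to (1), eliminating the whole metric, the electromagnetic potential and the frequency. Einstein's equations can be solved only if the matter equation already holds, so we first fix the gauge inside the action. This keeps the variational structure. At $\varepsilon=0$ the reduced functional has a compact set of minimizers, and such a set survives perturbation even when it is degenerate. The gauge conditions are recovered at the end from the Bianchi identity. This last step is the elliptic form of Choquet-Bruhat's argument, as in [ABS].

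## 2. The Newtonian minimizers

Fix $\alpha=\frac12$ and write $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $C^{m,\alpha}_\tau$ be the weighted Hölder space with norm
$$\sup_x\ \langle x\rangle^\tau\,\big\|f(x+\tfrac12\langle x\rangle\,\cdot)\big\|_{C^{m,\alpha}(B_1)} .$$
For the potentials $w=(k,a)$ and the matter field $u$ we use
$$X=C^{2,\alpha}_{3/4},\quad X^0=C^{0,\alpha}_{11/4},\qquad Y=e^{-\langle x\rangle/2}C^{2,\alpha}(\mathbb R^3),\quad Y^0=e^{-\langle x\rangle/2}C^{0,\alpha}(\mathbb R^3).$$
Components are measured in Euclidean norms, so $\mathcal G$ acts isometrically. The explicit Green functions, interior Schauder estimates and the maximum principle give the standard fact that
$$\Delta:X\to X^0\quad\text{and}\quad 1-\Delta:Y\to Y^0\quad\text{are isomorphisms.} \tag{5}$$
The space $Y_{\mathcal G}=Y\cap\mathcal H$ is dense in $\mathcal H$, by radial cutoff and mollification.

Hardy's inequality gives
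$$\|(-\Delta)^{-1}\langle u,v\rangle\|_\infty\le C\|u\|_2\|\nabla v\|_2 . \tag{6}$$
Hence $u\mapsto U_u$ is continuous from $H^1$ to the continuous functions vanishing at infinity. Define
$$\mathsf m(u)=\int|u|^2,\qquad \mathsf T(u)=\int|\nabla u|^2,\qquad \mathsf W(u)=\kappa\int U_u|u|^2,\qquad \mathcal E=\mathsf T-\mathsf W .$$

By (6), $\mathsf W\le C\mathsf m^{3/2}\mathsf T^{1/2}$, so $\mathcal E$ is bounded below when $\mathsf m$ is fixed. The dilation $b^{3/2}u(bx)$ preserves $\mathcal H$ and $\mathsf m$, and has energy $b^2\mathsf T-b\mathsf W$. So the infimum is negative; this is the Newtonian form of the hylomorphy condition. The map $u\mapsto b^2u(bx)$ multiplies $\mathsf m$ by $b$ and $\mathcal E$ by $b^3$. Therefore there is a unique $\sigma>0$ such that
$$\inf\{\mathcal E(u):u\in\mathcal H,\ \mathsf m(u)=m\}=-\frac{m^3}{3\sigma^2}\qquad\text{for all }m\ge0. \tag{7}$$
Set
$$\mathcal M=\{u\in\mathcal H:\ \mathsf m(u)=\sigma,\ \mathcal E(u)=-\sigma/3\}.$$

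**Lemma 4.** *A set of solutions of (3) that is compact in $H^1$ is compact in $Y$. Every $H^1$ solution satisfies $\mathsf T=\mathsf m/3$ and $\mathcal E=-\mathsf m/3$.*

*Proof.* On such a set, $U_u$ is uniformly bounded and tends to zero uniformly at infinity. Equation (3) bounds $u$ in $H^2\subset C^{0,1/2}$, and in particular $u\to0$ at infinity. Schauder estimates then bound $U_u$ and $u$ in $C^{2,\alpha}(\mathbb R^3)$.

Outside a fixed ball, $1-2\kappa U_u\ge9/16$. There Kato's inequality gives $\Delta|u|\ge\frac9{16}|u|$. Comparison with $Ce^{-3|x|/4}$, followed by interior estimates, gives $|\nabla^ju|\le Ce^{-3|x|/4}$ for $j\le3$, uniformly on the set. Compactness in $Y$ follows from the Arzelà–Ascoli theorem.

Testing (3) with $u$ and with $x\cdot\nabla u$ gives $\mathsf T+\mathsf m=2\mathsf W$ and $\mathsf T+3\mathsf m=5\mathsf W$. These imply the two identities. ∎

**Proposition 5.** *The set $\mathcal M$ is nonempty, consists of solutions of (3), and is compact in $Y$.*

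The use of long-range attraction in Step 3 follows an idea of Ghimenti and Van Schaftingen [GV].

*Proof.* By Lemma 4, it suffices to show that every minimizing sequence $(u_n)$ for (7) with $m=\sigma$ has a subsequence converging in $H^1$ to a solution of (3).

*Step 1: an approximate equation.* The sequence is bounded in $H^1$. By Ekeland's principle, after changing $u_n$ by $o(1)$ in $H^1$, there are numbers $\lambda_n$ with
$$-\Delta u_n+\lambda_nu_n-2\kappa U_{u_n}u_n\to0$$
in the dual of $\mathcal H$. The left side is $\mathcal G$-invariant, so it tends to zero in $H^{-1}$.

Optimizing over dilations gives $\mathsf W^2/(4\mathsf T)\le\sigma/3$ along the sequence. Also
$$\mathcal E=\frac{(2\mathsf T-\mathsf W)^2}{4\mathsf T}-\frac{\mathsf W^2}{4\mathsf T}.$$
Hence $2\mathsf T(u_n)-\mathsf W(u_n)\to0$, so $\mathsf T(u_n)\to\sigma/3$ and $\mathsf W(u_n)\to2\sigma/3$. Testing the approximate equation with $u_n$ gives $\lambda_n\to1$.

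*Step 2: a nonzero limit.* The Hardy–Littlewood–Sobolev inequality gives $\mathsf W(u)\le C\|u\|_{12/5}^4$, so $u_n\not\to0$ in $L^{12/5}$. By Lions' vanishing lemma [Li], along a subsequence there are points $y_n$ with $\int_{B_1(y_n)}|u_n|^2\ge c>0$.

The identity component of the image of $\mathcal G$ in $O(3)$ is trivial, a circle of rotations, or $SO(3)$. Let $\Sigma\subset\mathbb R^3$ be its fixed subspace. The distance from $y_n$ to $\Sigma$ is bounded. Otherwise the orbit of $B_1(y_n)$ would contain arbitrarily many disjoint balls, each carrying mass at least $c$. After moving $y_n$ by a bounded amount, we may assume $y_n\in\Sigma$.

The group $\mathcal G$ acts on $\Sigma$ through a finite group. Pass to a subsequence along which, for each $\gamma$, the distance $|\gamma y_n-y_n|$ is either bounded or tends to infinity. The elements of the first kind form a subgroup $\mathcal G_1$ of finite index $\nu$. Replace $y_n$ by the barycentre of its $\mathcal G_1$-orbit, which is again a bounded move. Now $\mathcal G_1$ fixes $y_n$, and for large $n$ the $\mathcal G$-orbit of $y_n$ consists of $\nu$ points whose mutual distances tend to infinity.

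Along a subsequence, $u_n(\cdot+y_n)\rightharpoonup v\ne0$, and $v$ is $\mathcal G_1$-invariant. The potentials $U_{u_n}(\cdot+y_n)$ converge to $U_v$ pointwise and boundedly. Indeed, the translates converge in $L^4_{\rm loc}$, and the mass at distance greater than $R$ contributes at most $\sigma/R$. So $v$ solves (3). Counting the mass near the $\nu$ points of the orbit gives
$$m_*:=\nu\,\mathsf m(v)\le\sigma .$$

*Step 3: $\nu=1$.* Suppose $\nu\ge2$, and let $R_n\to\infty$ be the least distance between points of the orbit. Take a smooth radial cutoff $\chi$ equal to $1$ on $B_{1/4}$ and supported in $B_{1/3}$. Put
$$v_n(x)=\chi\Big(\frac{x-y_n}{R_n}\Big)v(x-y_n),\qquad z_n=\sum_{\gamma\in\mathcal G/\mathcal G_1}\gamma v_n\in\mathcal H .$$
The summands have disjoint supports. All cross terms in $\mathsf W(z_n)$ are nonnegative, and a closest pair contributes at least $c/R_n$. By Lemma 4, $v$ decays exponentially and $\mathcal E(v)=-\mathsf m(v)/3$. Hence
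$$\mathsf m(z_n)=m_*+O(e^{-cR_n}),\qquad \mathcal E(z_n)\le-\frac{m_*}3-\frac c{R_n}+O(e^{-cR_n}).$$
But (7) and $m_*\le\sigma$ give $\mathcal E(z_n)\ge-m_*/3-O(e^{-cR_n})$. This is a contradiction.

*Step 4: strong convergence.* Since $\nu=1$, admissibility gives $y_n=0$ and $v\in\mathcal H$. By (7) and Lemma 4,
$$-\frac{\mathsf m(v)}3=\mathcal E(v)\ge-\frac{\mathsf m(v)^3}{3\sigma^2},$$
so $\mathsf m(v)\ge\sigma$. Thus $\mathsf m(v)=\sigma$ and $\mathsf T(v)=\sigma/3$. The $H^1$ norms converge, so $u_n\to v$ strongly. ∎

## 3. Compact sets of minimizers persist

The next lemma combines a variational Lyapunov–Schmidt reduction with the *curve selection lemma* [Ło]. The latter says that if $Z\subset\mathbb R^m$ is semianalytic and $z\in\overline Z$, then there is an analytic curve $c:(-\delta,\delta)\to\mathbb R^m$ with $c(0)=z$ and $c((0,\delta))\subset Z$.

**Lemma 6.** *Let $\mathcal Y$ be a real Banach space, continuously and densely embedded in a separable Hilbert space $\mathcal H$. Let $\mathcal O\subset\mathcal Y$ be open. Let $E$ and $\Phi$ be analytic maps from $(-\varepsilon_0,\varepsilon_0)\times\mathcal O$ to $\mathbb R$ and $\mathcal Y$ respectively, with*
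$$d_uE(\varepsilon,u)v=(\Phi(\varepsilon,u),v)_{\mathcal H}.$$
*Assume:*

1. *The set $\mathcal M$ of minimizers of $E(0,\cdot)$ on $\mathcal O$ is nonempty and compact in $\mathcal Y$.*
2. *For $u\in\mathcal M$, $d_u\Phi(0,u)=I-K_u$, where $K_u$ is compact on $\mathcal Y$. Moreover $K_u$ extends to a compact operator on $\mathcal H$ that depends norm-continuously on $u$.*

*Then there is an analytic curve $(\varepsilon(s),u_s)$, $|s|<\delta$, with $\varepsilon(0)=0$ and $u_0\in\mathcal M$, such that $\varepsilon(s)>0$ and $\Phi(\varepsilon(s),u_s)=0$ for $s>0$.*

*Proof.* The operators $K_u$ form a norm-compact family of compact operators on $\mathcal H$. By density, there is an orthogonal projection $\Pi$ onto a finite-dimensional subspace of $\mathcal Y$ such that $\|(I-\Pi)K_u\|_{\mathcal H\to\mathcal H}\le\frac12$ for all $u\in\mathcal M$. This projection is bounded on $\mathcal Y$. Put $\mathcal Y_1=(I-\Pi)\mathcal Y$.

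For $u\in\mathcal M$, the operator $(I-\Pi)d_u\Phi(0,u)$ on $\mathcal Y_1$ is injective and is a compact perturbation of the identity. Hence it is invertible. Define
$$\mathcal S=\{(\varepsilon,u):\ (I-\Pi)\Phi=0\ \text{ and }\ (I-\Pi)d_u\Phi|_{\mathcal Y_1}\text{ is invertible}\}.$$
By the analytic implicit function theorem, $\mathcal S$ is a finite-dimensional analytic submanifold on which $(\varepsilon,\Pi u)$ are local coordinates. It contains $\{0\}\times\mathcal M$. Choose a compact neighbourhood $\mathcal C$ of this set in $\mathcal S$.

A chart about a point of $\{0\}\times\mathcal M$ gives a continuous curve $(\varepsilon,\tilde u_\varepsilon)$ in $\mathcal C$ through that point. So for small $\varepsilon$ the slice of $\mathcal C$ at level $\varepsilon$ is nonempty and compact. Let $u^\varepsilon$ minimize $E(\varepsilon,\cdot)$ on it. Then
$$E(\varepsilon,u^\varepsilon)\le E(\varepsilon,\tilde u_\varepsilon)\to\min E(0,\cdot)\qquad(\varepsilon\to0).$$
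Thus every limit point of $u^\varepsilon$ lies in $\mathcal M$. It follows that $(\varepsilon,u^\varepsilon)$ is interior to $\mathcal C$ for small $\varepsilon$.

At this point, $\Phi=\Pi\Phi$ is orthogonal to the tangent space of the slice. Since $\Pi$ maps that tangent space onto $\Pi\mathcal Y$, we get $\Phi(\varepsilon,u^\varepsilon)=0$.

Let $u_0$ be a limit point of $u^\varepsilon$ as $\varepsilon\downarrow0$. In a chart of $\mathcal S$ about $(0,u_0)$, apply curve selection to the semianalytic set $\{\Pi\Phi=0,\ \varepsilon>0\}$. ∎

## 4. The reduced functional

### 4.1 The gauge-fixed action

Let
$$\Lambda=\sqrt{-g}\,g^{\mu\nu}\big(\Gamma^\alpha_{\mu\beta}\Gamma^\beta_{\nu\alpha}-\Gamma^\alpha_{\mu\nu}\Gamma^\beta_{\alpha\beta}\big)$$
be Einstein's first-order Lagrangian, which differs from $\sqrt{-g}R$ by a divergence. Put
$$h=g-\eta,\qquad \bar h=h-\tfrac12(\operatorname{tr}_\eta h)\eta,\qquad H_\nu=\partial^\mu\bar h_{\mu\nu},\qquad L=\partial_iA_i .$$
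Indices on $\partial,h,H,k,a$ are raised with $\eta$. Define
$$\mathscr L^\circ=-\tfrac12\Lambda+\sqrt{-g}\Big(\tfrac12F_{\mu\nu}F^{\mu\nu}+\langle D^\mu\psi,D_\mu\psi\rangle+V(|\psi|^2)\Big),$$
$$\mathscr L=\mathscr L^\circ+\tfrac14H^\nu H_\nu+L^2 .$$

For time-independent $g,A$ and $\psi=e^{-i\omega t}\phi$, these are $\mathcal G$-invariant Lagrangians on $\mathbb R^3$. Their Euler–Lagrange expressions agree with the four-dimensional ones, because the total time derivative in the first variation vanishes for such fields and variations. For $\mathscr L$, the expressions with respect to $g_{\mu\nu}$, $A_\nu$ and $\phi$ are
$$\tfrac12\big[\sqrt{-g}\,(G^{\mu\nu}-T^{\mu\nu})-P^{\mu\nu}\big], \tag{8}$$
$$-2\big[\sqrt{-g}\,(\nabla_\mu F^{\mu\nu}+q\,\mathfrak j^\nu)+\partial^\nu L\big], \tag{9}$$
$$2\sqrt{-g}\,e^{i\omega t}\big(-D^\mu D_\mu\psi+V'(|\psi|^2)\psi\big), \tag{10}$$
where
$$P^{\mu\nu}=\tfrac12\big(\partial^\mu H^\nu+\partial^\nu H^\mu-\eta^{\mu\nu}\partial_\alpha H^\alpha\big).$$
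The linearized Einstein tensor at $\eta$ is $-\frac12\Delta\bar h^{\mu\nu}+P^{\mu\nu}$. So the linear parts of (8) and (9) are $-\frac14\Delta\bar h^{\mu\nu}$ and $-2\eta^{\nu\mu}\Delta A_\mu$.

### 4.2 Rescaling

Substitute (4) and $\omega=\sqrt{1-\varepsilon^2\lambda}$, where $\lambda\in\mathbb R$ is a new unknown. Write $\mathscr L(x)=\varepsilon^6\mathscr L_\varepsilon(\varepsilon x)$ and $V(s)=s+s^2V_1(s)$. With $w=(k,a)$, $\Omega=\omega+\varepsilon^2qa_0$ and $\tilde D_j=\partial_j-i\varepsilon qa_j$, we obtain
$$\begin{aligned}\mathscr L_\varepsilon=Q(\varepsilon^2k)[\nabla w]+\sqrt{-g}\,\Big(&g^{ij}\langle\tilde D_iu,\tilde D_ju\rangle-\frac{2g^{0j}\Omega}{\varepsilon}\langle iu,\tilde D_ju\rangle\\&+\frac{1+g^{00}\Omega^2}{\varepsilon^2}|u|^2+\varepsilon^2|u|^4V_1(\varepsilon^4|u|^2)\Big).\end{aligned} \tag{11}$$
Here $g=\eta+\varepsilon^2k$, and $Q$ is a quadratic form in $\nabla w$ whose coefficients are analytic functions of $\varepsilon^2k$.

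We have $g^{0j}=O(\varepsilon^2)$ and $g^{00}=-1-\varepsilon^2k_{00}+O(\varepsilon^4)$. So the singularities of (11) at $\varepsilon=0$ are removable, and
$$\mathscr L_0=Q(0)[\nabla w]+|\nabla u|^2+(\lambda-k_{00}-2qa_0)|u|^2 . \tag{12}$$
Let $\mathcal A(\varepsilon,\lambda,w,u)=\int\mathscr L_\varepsilon$. Let $\mathsf E_w$ and $2\mathsf E_u$ be the Euler–Lagrange expressions of $\mathscr L_\varepsilon$ with respect to $w$ and $u$.

**Lemma 7.** *On any bounded set of $(\lambda,w,u)\in\mathbb R\times X\times Y$, and for $|\varepsilon|$ small, the maps $\mathcal A$, $\mathsf E_w$ and $\mathsf E_u$ are analytic with values in $\mathbb R$, $X^0$ and $Y^0$. Their derivatives of each order are bounded, and*
$$d_{(w,u)}\mathcal A\,(\dot w,\dot u)=\int\mathsf E_w\cdot\dot w+2\langle\mathsf E_u,\dot u\rangle\qquad\text{for }(\dot w,\dot u)\in X\times Y .$$

*Proof.* Regard the coefficients in (11) as functions of $\varepsilon$, $\lambda$ and the real components of $w$ and $u$. They are holomorphic on any prescribed complex polydisc in $(\lambda,w,u)$, provided $|\varepsilon|$ is small. Substituting into their power series gives analytic maps, with bounded derivatives, into the Banach algebra $C^{0,\alpha}_0$. The same holds for the partial derivatives of the coefficients. Denote any such coefficient by $c$.

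The Lagrangian is a sum of terms $c\,\partial w\,\partial w\in C^{0,\alpha}_{7/2}\subset L^1$ and of terms $c$ times a quadratic monomial in $(u,\partial u)$, which decay exponentially. The expression $\mathsf E_w$ is a sum of terms of these two types and of terms $c\,\partial^2w$, so it lies in $X^0$. The expression $\mathsf E_u$ is a linear combination of $u,\partial u,\partial^2u$ with coefficients $c$ or $c\,\partial w$, so it lies in $Y^0$. All these products are bounded multilinear maps.

In the first variation, the boundary term on $|x|=R$ is $O(R^2R^{-7/4}R^{-3/4})$, which tends to zero. ∎

### 4.3 Eliminating the metric, the potential and the frequency

Fixing the charge would mean subtracting $\sigma\lambda$ from $\mathcal A$. Since $\mathscr L_0$ is linear in $\lambda$, we also subtract a quadratic term, which lets us eliminate $\lambda$:
$$\mathcal B=\mathcal A-\sigma\lambda-\frac\sigma8(\lambda-1)^2 .$$
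The added terms do not affect the field equations. Choose $\rho$ so large that
$$\mathcal M\subset\mathcal O:=\{u\in Y_{\mathcal G}:\ \|u\|_Y<\rho,\ \mathsf m(u)<4\sigma\}.$$
For $u\in\mathcal O$, consider the equations
$$\partial_\lambda\mathcal B=0,\qquad \mathsf E_w=0. \tag{13}$$
At $\varepsilon=0$, by (12) and the linear parts found in §4.1, they read
$$\tfrac\sigma4(\lambda-1)=\mathsf m(u)-\sigma,\qquad -\Delta\bar k^{\mu\nu}=4\delta^\mu_0\delta^\nu_0|u|^2,\qquad -\Delta a^\nu=q\,\delta_0^\nu|u|^2 .$$
The map $k\mapsto\bar k$ is an involution. So by (5), the linear operator acting on $(\lambda,w)$ is a fixed isomorphism from $\mathbb R\times X$ to $\mathbb R\times X^0$. The solution $(\lambda_0(u),w_0(u))$ is
$$\lambda=1+\frac4\sigma(\mathsf m(u)-\sigma),\qquad k_{\mu\nu}=2U_u\delta_{\mu\nu},\qquad a=-qU_u\,dt . \tag{14}$$

By Lemma 7, (13) takes the form
$$(\lambda,w)=(\lambda_0(u),w_0(u))+\varepsilon\,\mathcal R(\varepsilon,\lambda,w,u),$$
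where $\mathcal R$ is bounded and Lipschitz on bounded sets. For small $|\varepsilon|$, this is a contraction on a fixed large ball about the origin, uniformly in $u\in\mathcal O$. Its unique fixed point $(\lambda(\varepsilon,u),w(\varepsilon,u))$ is analytic in $(\varepsilon,u)$.

By uniqueness, $w(\varepsilon,u)$ is $\mathcal G$-invariant. If $q=0$, then $a\mapsto-a$ is also a symmetry of the action, so uniqueness gives $a=0$.

Define the **reduced functional** and its gradient by
$$E(\varepsilon,u)=\mathcal B,\qquad \Phi(\varepsilon,u)=(1-\Delta)^{-1}\mathsf E_u,$$
both evaluated at $(\varepsilon,\lambda(\varepsilon,u),w(\varepsilon,u),u)$. Since $w$ and $u$ are invariant, so is $\mathsf E_u$, and $\Phi$ takes values in $Y_{\mathcal G}$. This expresses that the symmetry class is a natural constraint. Give $\mathcal H$ twice the usual $H^1$ inner product. Then (13) and Lemma 7 give $d_uE\,v=(\Phi,v)_{\mathcal H}$.

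### 4.4 The hypotheses of Lemma 6

We take $\mathcal Y=Y_{\mathcal G}$.

*Hypothesis 1.* The part of $\int\mathscr L_0$ that depends on $w$ is a quadratic form plus a linear form. At its critical point it equals half the linear form. By (14), this is
$$-\tfrac12\int(2U_u-2q^2U_u)|u|^2=-\mathsf W(u).$$
Hence
$$\mathcal A(0,\lambda,w_0(u),u)=\mathcal E(u)+\lambda\,\mathsf m(u). \tag{15}$$
Write $\mathsf m(u)=\sigma(1+y)$, so that $-1\le y<3$ on $\mathcal O$ and $\lambda_0=1+4y$. By (7),
$$E(0,u)=\mathcal E(u)+\sigma y+2\sigma y^2\ \ge\ -\frac\sigma3+\sigma y^2\Big(1-\frac y3\Big)\ \ge\ -\frac\sigma3 .$$
Equality holds throughout exactly when $u\in\mathcal M$. Proposition 5 now gives hypothesis 1.

*Hypothesis 2.* We have
$$\Phi(0,u)=u-(1-\Delta)^{-1}\big[2\kappa U_uu-(\lambda_0(u)-1)u\big].$$
On $\mathcal M$ we have $\lambda_0=1$, so
$$K_uv=(1-\Delta)^{-1}\Big[2\kappa U_uv+4\kappa\big((-\Delta)^{-1}\langle u,v\rangle\big)u-\frac8\sigma\Big(\int\langle u,v\rangle\Big)u\Big].$$
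The bracket is compact from $Y$ to $Y^0$. For the first term, this follows from the Arzelà–Ascoli theorem and the decay of $U_u\in X$. The second term factors through the compact embedding $X\subset C^{0,\alpha}(\mathbb R^3)$. The third has rank one.

The bracket is also compact from $H^1$ to $L^2$. Let $v_n\rightharpoonup0$ in $H^1$. Then $U_uv_n\to0$ in $L^2$, by Rellich's theorem and the decay of $U_u$. By (6), $(-\Delta)^{-1}\langle u,v_n\rangle$ tends to zero pointwise and boundedly, so dominated convergence handles the second term. Norm-continuity in $u$ also follows from (6).

Lemma 6 therefore gives an analytic curve $(\varepsilon(s),\lambda_s,w_s,u_s)$. It starts at $(0,1,w_0(u_0),u_0)$ with $u_0\in\mathcal M$. For small $s>0$ we have $\varepsilon>0$, and the fields (4) make (8), (9) and (10) vanish.

## 5. Proof of Theorem 2

Take $s>0$ small.

**Regularity.** The principal symbol of the system (8)–(10) depends only on the value of $g$. At $g=\eta$ it is $|\xi|^2$ times an invertible matrix. Since $\|g-\eta\|_\infty=O(\varepsilon^2)$, the system is elliptic. A $C^{2,\alpha}$ solution of an analytic second-order elliptic system is real-analytic [Mo, §§6.7–6.8]. So $g$, $A$ and $\phi$ are analytic on all of $\mathbb R^3$.

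**The gauge terms vanish.** The Klein–Gordon equation (10) implies $\nabla_\nu\mathfrak j^\nu=0$. Taking the divergence of (9) then gives $\Delta L=0$. Since $L\to0$ at infinity, $L=0$, and Maxwell's equations hold.

The Maxwell and Klein–Gordon equations imply $\nabla_\mu T^{\mu\nu}=0$. By the Bianchi identity and (8),
$$0=\partial_\mu P^{\mu\nu}+\Gamma^\nu_{\alpha\beta}P^{\alpha\beta}=\tfrac12\Delta H^\nu+\Gamma^\nu_{\alpha\beta}P^{\alpha\beta}.$$
Thus $|\Delta H|\le C|\nabla g||\nabla H|$ in Euclidean norms. Since $H=O(|x|^{-7/4})$ and $\nabla H=O(|x|^{-11/4})$, we may integrate $\sum_\nu H^\nu\Delta H^\nu$ by parts. The Hölder and Sobolev inequalities give
$$\|\nabla H\|_2^2\le C\|\nabla g\|_3\|\nabla H\|_2\|H\|_6\le C\varepsilon^2\|\nabla k\|_3\|\nabla H\|_2^2 .$$
The norm $\|\nabla k\|_3$ is bounded along the curve. So $H=0$ for small $s$. Hence $P=0$, and **the full system (1) holds**.

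**Global geometry.** The metric is uniformly close to $\eta$. So $\partial_t$ is timelike and the slices are spacelike. Causal curves satisfy $|dx/dt|\le2$, so the slices are Cauchy surfaces.

Along a geodesic $c$, the quantity $g(\dot c,\dot c)+2g(\partial_t,\dot c)^2$ is constant. It is uniformly comparable to the squared Euclidean length of $\dot c$. So $(c,\dot c)$ stays in a compact set on bounded parameter intervals, and $g$ is geodesically complete.

**Asymptotics.** Apart from the Laplacians, every term of (8) and (9) is of type $c\,h\,\partial^2(h,A)$, of type $c\,\partial(h,A)\,\partial(h,A)$, or exponentially decaying. Hence $\Delta h$ and $\Delta A$ lie in $C^{0,\alpha}_{7/2}$.

For $f\in C^{0,\alpha}_{7/2}$ one has
$$(-\Delta)^{-1}f=\frac1{4\pi|x|}\int f+O_2(|x|^{-3/2}).$$
This follows by splitting the Newtonian integral at $|y|=|x|/2$ and applying Schauder estimates. So there are constants $c_{\mu\nu}$ and $c_\mu$ with $h_{\mu\nu}=c_{\mu\nu}/|x|+O_2(|x|^{-3/2})$ and $A_\mu=c_\mu/|x|+O_2(|x|^{-3/2})$.

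The conditions $H=0$ and $L=0$ force $\bar c_{i\nu}=0$ and $c_i=0$. Writing $\bar c_{00}=4M$, we get $c_{\mu\nu}=2M\delta_{\mu\nu}$. Gauss's law gives $c_0=-qN$. This proves (2), so the solution is a boson star.

**Parts (a), (b) and (d).** The function $1-\omega^2=\varepsilon(s)^2\lambda_s$ is analytic at $s=0$, vanishes there, and is positive for small $s>0$. So its derivative is positive for small $s>0$, and $\omega$ can be used as an analytic parameter. Together with (14), this gives (a).

Next,
$$4\pi N=\varepsilon\int\sqrt{-g}\,\Big(-g^{00}\Omega|u|^2+\varepsilon g^{0j}\langle iu,\tilde D_ju\rangle\Big)=\varepsilon\,(\sigma+o(1)). \tag{16}$$
This is also analytic in $s$, so the same argument gives (b). Part (d) was proved in §4.3.

**Part (c).** We first show that
$$8\pi M=8\pi\omega N+\int\mathscr L^\circ\,dx . \tag{17}$$
Pull the fields back by $t\mapsto e^\tau t$. This multiplies $\omega$, $g_{0j}$ and $A_0$ by $e^\tau$, and $g_{00}$ by $e^{2\tau}$. Christoffel symbols transform as tensors under linear maps, so $\mathscr L^\circ$ is multiplied by $e^\tau$. Differentiate at $\tau=0$ and use (1):
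$$\mathscr L^\circ=\omega\,\partial_\omega\mathscr L^\circ+\partial_i\Theta^i,\qquad \Theta^i=\sum_{\varphi\in\{g_{00},\,g_{0j},\,A_0\}}\dot\varphi\,\frac{\partial\mathscr L^\circ}{\partial(\partial_i\varphi)} .$$
Here $\partial_\omega\mathscr L^\circ=-2\sqrt{-g}\,\mathfrak j^0$, whose integral is $-8\pi N$.

By (2), only the $g_{00}$ term contributes to the flux of $\Theta$ at infinity. Up to an error $O(|x|^{-5/2})$, this term can be evaluated on the metric $-e^{2\beta}dt^2+e^{2\zeta}|dx|^2$ with $-\beta=\zeta=M/|x|$. For arbitrary $\beta$ and $\zeta$, direct computation gives
$$\Lambda=e^{\beta+\zeta}\big(4\nabla\beta\cdot\nabla\zeta+2|\nabla\zeta|^2\big).$$
Since $\dot\beta=1$, we get $\Theta=-2\nabla(M/|x|)+O(|x|^{-5/2})$. Its flux is $8\pi M$, which proves (17).

The gauge terms vanish, so $\int\mathscr L^\circ=\varepsilon^3\mathcal A$. By (15), $\mathcal A\to\mathcal E(u_0)+\sigma=2\sigma/3$. Combining (16), (17) and $\varepsilon^2\sim2(1-\omega)$ gives
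$$\frac MN=\omega+\frac{\varepsilon^2}3+o(\varepsilon^2)=1-\frac{1-\omega}3+o(1-\omega).\qquad ∎$$

## 6. Proofs of Theorem 1 and Corollary 3

### Proof of Theorem 1

Let $\mathcal G$ be generated by:

* the rotations by angle $\vartheta$ about the $x_3$-axis, paired with multiplication by $e^{i\ell\vartheta}$;
* the reflection $x_2\mapsto-x_2$, paired with complex conjugation;
* the reflection $x_3\mapsto-x_3$, paired with multiplication by $p$.

Then $\mathcal H$ consists of the $H^1$ functions $e^{i\ell\theta}f(r,x_3)$ with $f$ real and of parity $p$. The group is admissible. Theorem 2 gives the branch, its symmetries, and $0<M<N$. It remains to compute $J$ and to prove that $f$ is positive.

**Angular momentum.** Let $Z=\partial_\theta$. By Stokes' theorem and Einstein's equations, the Komar angular momentum is
$$J=\frac1{8\pi}\int\sqrt{-g}\,T^0{}_\mu Z^\mu\,dx.$$
We have $Z^\mu D_\mu\psi=i(\ell-qA(Z))\psi$. Since $A$ is axisymmetric, $Z^\mu F_{\mu\alpha}=-\partial_\alpha(A(Z))$. Using Gauss's law, we find
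$$\sqrt{-g}\,T^0{}_\mu Z^\mu=2\ell\sqrt{-g}\,\mathfrak j^0-2\,\partial_i\big(\sqrt{-g}\,F^{0i}A(Z)\big).$$
By (2), $F^{0i}A(Z)=O(|x|^{-5/2})$, so the last term integrates to zero. Thus $J=\ell N$, the relation known from [SM, CKK].

**Positivity.** Let $\mathcal D=\{r>0\}$ if $p=1$, and $\mathcal D=\{r>0,\ x_3>0\}$ if $p=-1$. For $v=e^{i\ell\theta}f\in\mathcal H$, let $v^\sharp\in\mathcal H$ be the function that equals $e^{i\ell\theta}|f|$ on $\mathcal D$. At almost every point, $(v^\sharp,\nabla v^\sharp)=\pm(v,\nabla v)$.

In $\mathsf E_u$, freeze $\varepsilon$, $\lambda$, $w$ and the factor $V'(\varepsilon^4|u|^2)$ at their values on the curve. This gives a symmetric linear operator. Let $\mathfrak q_s$ be its quadratic form on $\mathcal H$. The form is norm-continuous in $s$, has $u_s$ in its kernel, and satisfies $\mathfrak q_s(v^\sharp)=\mathfrak q_s(v)$. Also
$$\mathfrak q_0(v)=\int|\nabla v|^2+(1-2\kappa U_{u_0})|v|^2 .$$
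If $e^{i\ell\theta}f$ is an eigenfunction of $\mathfrak q_s$, then $f$ satisfies a real linear elliptic equation on the connected set $\mathcal D$. By the strong maximum principle, $f\ge0$ on $\mathcal D$ implies $f>0$ on $\mathcal D$.

Since $u_0^\sharp\in\mathcal M$ has the same potential as $u_0$, it lies in the kernel of $\mathfrak q_0$. So the profile of $u_0$ has a strict sign on $\mathcal D$.

The essential spectrum of $\mathfrak q_0$ lies in $[1,\infty)$, so the bottom of its spectrum is an eigenvalue. If $v$ is a corresponding eigenfunction, so is $v^\sharp$. Hence the profile of $v$ has a strict sign on $\mathcal D$, and $v$ is not $L^2$-orthogonal to $u_0$. The lowest eigenvalue is therefore $0$, and it is simple. It follows that $\mathfrak q_0$ is $H^1$-coercive on the $L^2$-orthogonal complement $u_0^\perp$.

For small $s$, the form $\mathfrak q_s$ is still coercive on $u_0^\perp$, and $\mathcal H=\mathbb Ru_s\oplus u_0^\perp$. So $\mathfrak q_s$ vanishes only on $\mathbb Ru_s$. Since $\mathfrak q_s(u_s^\sharp)=0$, we get $u_s^\sharp=\pm u_s$. The sign is constant by continuity. After replacing $\psi$ by $-\psi$ if necessary, $f>0$ on $\mathcal D$. ∎

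### Proof of Corollary 3

In each case we include in $\mathcal G$ the pair consisting of the identity and complex conjugation. Invariance under it makes $\phi$ real and gives $g_{0j}=A_j=0$. So the solutions from Theorem 2 are static.

**(1)** Add this pair to the group used for Theorem 1, with $\ell=0$ and $p=-1$.

**(2)** Let $\mathcal P\subset O(3)$ be the full symmetry group of the solid, and use the pairs $(O,\det O)$ with $O\in\mathcal P$. Antisymmetrizing a small bump about a point with trivial stabilizer shows that $\mathcal H\neq0$. The group $\mathcal P$ acts irreducibly on $\mathbb R^3$ and on $\mathfrak{so}(3)$. So $\mathcal G$ is admissible, and the slice metric at the origin is a multiple of the Euclidean metric.

Let $\phi_*$ be the first nonzero homogeneous term in the Taylor series of $\phi$ at the origin. It is odd under the reflections in $\mathcal P$, so it is neither constant nor radial. The Killing fields $\xi$ of the slice with $\xi(\phi^2)=0$ form a $\mathcal P$-invariant vector space. By analyticity, they satisfy $\xi\phi=0$.

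At lowest order this gives $\xi(0)\cdot\nabla\phi_*=0$. If some $\xi(0)$ were nonzero, irreducibility would make $\phi_*$ constant. So all these fields vanish at the origin.

Their linear parts then lie in $\mathfrak{so}(3)$ and annihilate $\phi_*$. If one were nonzero, irreducibility would make $\phi_*$ radial. So each $\xi$ has zero one-jet at the origin. A Killing field with this property vanishes identically.

**(3)** Use the pairs $(O,\varrho(O))$ with $O\in O(3)$, where $\varrho$ is the orthogonal representation on real spherical harmonics of degree $\ell$. The stabilizer of a point $x\ne0$ fixes exactly the line spanned by $(Y_{\ell m}(x/|x|))_m$. So the group is admissible, and the invariant fields have the stated form. ∎
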